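# Rigorous finite size and temperature corrections in the $J_1-J_2$ antiferromagnet on a strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the $J_1-J_2$ Heisenberg antiferromagnet with $0\le J_2/J_1<1/2$ and large spin $S$, we prove that the free energy of an $L\times\infty$ strip differs from the bulk ground-state energy by the universal contribution of two free magnons. The relative error is small uniformly in large widths and low temperatures. At every fixed, sufficiently large $S$ this establishes the $L^{-3}$ Casimir law, the $T^3$ thermal law and the crossover between them for the spin Hamiltonian itself.

---

Spin-wave theory predicts universal size and temperature corrections in Néel-ordered magnets. Pisanova, Ivanov and Tonchev [1] calculated them for the $J_1-J_2$ strip in Takahashi's approximation [2]. Effective field theory gives these corrections together with several higher orders [3–5], on the assumption that magnons are the only soft excitations. On the rigorous side, reflection positivity proves Néel order [6–8], now also for $S=1/2$ on the square lattice [9], but it does not count the low-lying states. The spin-wave free energy at fixed spin has been proved for ferromagnets [10,11], whose ground states are explicit. We know of no such result for the Heisenberg antiferromagnet in two or more dimensions. The purity bootstrap, introduced for the Haldane gap [12] and extended in Refs. [13,14], does control finite-size free energies, but in gapped phases.

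Here we extend that bootstrap to the gapless Néel phase. We set $\hbar=k_B=J_1=1$, fix $\alpha=J_2/J_1\in[0,1/2)$, and take a periodic $L_1\times L_2$ lattice with even sides. In terms of $\mathbf n_r=(-1)^r\mathbf S_r/S$, where $(-1)^r=(-1)^{r_1+r_2}$, the Hamiltonian is, up to a constant that we drop,

$$H=\frac{S^2}{2}(\mathbf n,E\mathbf n),\qquad E(k)=4-2\cos k_1-2\cos k_2-4\alpha(1-\cos k_1\cos k_2).\tag{1}$$

The bracket sums over sites and components. The function $E\ge0$ vanishes only at $k=0$, where $E\simeq(1-2\alpha)k^2$. The classical stiffness and velocity are $\rho_s=(1-2\alpha)S^2$ and $c=S\sqrt{8(1-2\alpha)}$.

Let $e_\infty$ be the exact ground-state energy per spin of the infinite lattice, and $f(L,T)$ the exact free energy per spin of the strip $L_1=L$, $L_2=\infty$. Our main result is the following.

*For every $\delta>0$ there are $S_0$ and $L_0$, depending only on $\delta$ and $\alpha$, such that*

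$$\big|f(L,T)-e_\infty+c\,\Phi(L,c/T)\big|\le\delta\,c\,\Phi(L,c/T),\tag{2}$$

$$\Phi(a,a')=\frac1{2\pi}\sum_{(m,n)\ne(0,0)}(m^2a^2+n^2a'^2)^{-3/2},\tag{3}$$

*for all $S\ge S_0$, all even $L\ge L_0$ and all $T\le c/L_0$. The cases $L=\infty$ and $T=0$ are included.*

In particular, $L$ and $1/T$ may tend to infinity at fixed $S$.

Write $\beta=1/T$, $L_3=c\beta$, $V=L_1L_2L_3$ and $Z=\operatorname{Tr}e^{-\beta H}$. We first prove that

$$\ln Z=-e_\infty V/c+\ln Z_0+o(1)\tag{4}$$

as $S\to\infty$ and $\min L_i\to\infty$ at unrelated rates, with bounded ratios $L_i/L_j$. Here $Z_0$ is the partition function of a rotor and two magnons [4],

$$\ln Z_0=\ln\frac{2\rho_sL_1L_2}{cL_3}+V\Phi(L_1,L_2)-2\sum_{k_\perp\ne0}\ln\big(1-e^{-L_3|k_\perp|}\big),\tag{5}$$

with $k_i\in2\pi\mathbb Z/L_i$ and $k_\perp=(k_1,k_2)$. Poisson summation gives the standard equivalent form, symmetric in the three lengths,

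$$Z_0=\frac{2\rho_sV}{c}e^{-D(L)},\qquad D(L)=\lim_{R\to\infty}\Big[\sum_{k\ne0}-V\!\int\!\frac{d^3k}{(2\pi)^3}\Big]\theta(k/R)\ln k^2 .\tag{6}$$

The cutoff $\theta$ is smooth, compactly supported and equal to one near zero. Note that $D(bL)=D(L)+2\ln b$.

The idea of the proof is to give the magnons a mass by pinning block averages of $\mathbf n$. In the pinned model, doubling the system squares the finite-size error. The cost of then doubling the blocks can be computed with an error that is small at every scale. Below, $C$ denotes constants independent of $S$ and of the overall size.

*Basic inequalities:*

For a matrix function $Y(s)$ with Hermitian part $\operatorname{Re}Y$,

$$\Big|\operatorname{Tr}\mathcal T\exp\int_0^mY\,ds\Big|\le\exp\Big\{\frac1m\int_0^m\ln\operatorname{Tr}e^{m\operatorname{Re}Y(s)}\,ds\Big\}.\tag{7}$$

To see this, split each short time step into a positive and a unitary factor and use Hölder's inequality for traces. Operators inserted on the left multiply the bound by their norms.

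We also need a spatial transfer matrix (compare Refs. [7,14]). Adjacent columns are coupled by $-S^2$ times a matrix with eigenvalues $1-2\alpha\cos k_2>0$. Their coupling is therefore $-\sum_aO_{j,a}O_{j+1,a}$, where $O_{j,a}$ are real linear combinations of the components of $\mathbf n$ in column $j$.

In a Trotter step $\tau$, apply first the terms inside the columns, then the factors $1+\tau\sum_aO_{j,a}O_{j+1,a}$ with even $j$, and then those with odd $j$. Expand and take the trace column by column. An even column gives a matrix $\mathsf A[\psi]$, whose indices list the terms chosen on its left and right. Here $\psi$ is any complex, time-dependent field coupled to $\mathbf n$ in that column. Time reversal is antiunitary and maps the operators $\mathbf n$ of an even column to those of an odd one, so an odd column gives $\mathsf A[\bar\psi]^\dagger$. The partition function is thus the Trotter limit of

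$$\operatorname{Tr}\big(\mathsf A[\psi_0]\,\mathsf A[\bar\psi_1]^\dagger\,\mathsf A[\psi_2]\,\mathsf A[\bar\psi_3]^\dagger\cdots\big).\tag{8}$$

Inequalities derived from (8) are understood at finite $\tau$ and then passed to the limit. In particular, $\ln Z$ is convex and $L_i^{-1}\ln Z$ is nonincreasing in each $L_i$.

Let $\mathbf N$ be the lattice average of $\mathbf n_r$. For real $\xi$ and real $h_r$ with $\sum_rh_r=0$, Gaussian domination [6,7] reads

$$\operatorname{Tr}e^{-\beta H+\xi\cdot\mathbf N+(h,\mathbf n)}\le\exp\Big\{\frac{(h,E^{-1}h)}{2\beta S^2}\Big\}\operatorname{Tr}e^{-\beta H+\xi\cdot\mathbf N}.\tag{9}$$

Indeed, replace $\mathbf n_r$ by $\mathbf n_r-g_r$ in (1). Hölder's inequality applied to (8), in both directions in turn, bounds the resulting trace by its value at constant $g$, which is its value at $g=0$. Taking $h=\beta S^2Eg$ gives (9).

For Hermitian $O$, let $(O;O)$ be the Duhamel product and $d_O=\beta\langle[O,[H,O]]\rangle$, with any static field included in $H$. The spectral representation [6] and $1\le x\coth x\le1+\min(x^2/3,|x|)$ give

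$$0\le\langle O^2\rangle-(O;O)\le\min\Big\{\frac{d_O}{12},\ \frac12\sqrt{d_O\,(O;O)}\Big\}.\tag{10}$$

For $|\xi|\le\beta S^2L_1L_2$, Eqs. (9) and (10) bound the normalized Fourier modes with $k\neq0$:
$$\langle\mathbf n_k^\dagger\cdot\mathbf n_k\rangle\le \frac{C}{SL_3k^2}+\frac{C}{S|k|}.$$

Let $\mathbf N_\Lambda$ be the average of $\mathbf n_r$ over a rectangle $\Lambda$ with sides of order $b$, where $\min L_i\ge b/C$. Since $\mathbf n_r^2=1+1/S$,
$$1+\frac1S-\langle\mathbf N_\Lambda^2\rangle\le\frac{C}{L_1L_2}\sum_{k\ne0}\min(1,b^2k^2)\langle\mathbf n_k^\dagger\cdot\mathbf n_k\rangle\le\frac{C}{SL_1L_2}\sum_{k\ne0}\min\Big(b,\frac1{|k|}\Big).$$
Together with $\mathbf N_\Lambda^2\le1+1/S$, this yields

$$\big\langle|1-\mathbf N_\Lambda^2|\big\rangle\le C/S.\tag{11}$$

The bound is uniform in $b$ and holds on arbitrarily long tori.

*Long-wavelength fluctuations:*

Take $L_i=bm_i$ with $b$ even and fixed integers $m_i$. In units of $b$, space-time is a torus of $v=m_1m_2m_3$ unit cubes. The time $s\in[0,m_3]$ is generated by
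$$\mathsf H=\frac{bH}{c}=\frac{(\mathbf n,\tilde E\mathbf n)}{2\varepsilon^2},\qquad \tilde E=\frac{E}{1-2\alpha},\qquad\varepsilon^2=\frac{c}{\rho_sb}=\frac{w}{Sb},\qquad w^2=\tilde E(\pi,\pi).$$
Define

$$Z[\psi]=\operatorname{Tr}\mathcal T\exp\int_0^{m_3}\!\Big[-\mathsf H+b^{-2}\sum_r\psi(r/b,s)\cdot\mathbf n_r\Big]ds,\qquad G_{S,b}(\xi,u)=\frac{Z[\xi/v+u/\varepsilon]}{Z}.\tag{12}$$

Here $\xi\in\mathbb C^3$, and $u$ is a $\mathbb C^3$-valued finite combination of plane waves and indicators of half-open unit cubes, with zero mean. For large $b$ its lattice mean also vanishes exactly. We study $G_{S,b}$ along an arbitrary sequence $S,b\to\infty$.

Following McBryan and Spencer [15], we make an imaginary rotation before applying (7). For real periodic functions $q$ and $\mathbf p$, conjugate the evolution by $e^{X_2}e^{X_1}$, where
$$X_1=\varepsilon\sum_rq(r/b,s)S_r^y,\qquad X_2=\frac1{\varepsilon b^2}\sum_r\mathbf p(r/b,s)\cdot\mathbf n_r .$$
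The trace is unchanged. Up to $o(1)$ in norm, the Hermitian part of the new generator is

$$-\mathsf H+\frac{\operatorname{Re}\xi\cdot\mathbf N}{m_3}+(h,\mathbf n)+Q,\qquad h_r=\frac{\operatorname{Re}u+\dot{\mathbf p}}{\varepsilon b^2}+(-1)^r\frac{w\,\dot q}{\varepsilon b}\,\mathbf e_y .\tag{13}$$

The operator $Q$ is a sum of $O(b^2)$ terms $n_r^a$ and $n_r^an_{r'}^{a'}$, $r\ne r'$, with real coefficients $O(b^{-2})$.

To verify (13), note that $X_1$ and $X_2$ rotate the spin at $r$ through the imaginary angles $\varepsilon q\mathbf e_y$ and $(-1)^r\varepsilon\mathbf p/(wb)$. There are three kinds of terms.

- A bond feels only the relative rotation, a product of three rotations through imaginary angles $O(\varepsilon/b)$. Its first order is anti-Hermitian, its second order goes into $Q$, and the remainders sum to $O(\varepsilon/b)$.
- In the source, $X_1$ replaces $n^x$ by $n^x-i\varepsilon qn^z$ and $n^z$ by $n^z+i\varepsilon qn^x$, which contributes to $Q$. All other changes are $O(\varepsilon+1/b)$.
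- The derivatives $\dot X_1,\dot X_2$ give the terms $\dot q,\dot{\mathbf p}$ in $h$. Their commutators with $X_2$ are anti-Hermitian, and higher commutators are $O(\varepsilon/b)$.

If $\sum_rh_r=0$ at each time, Eqs. (7) and (9) remove $h$ at the cost of the factor $\exp\{\frac12\varepsilon^2\int(h,\tilde E^{-1}h)ds\}$. We proceed in three steps.

(i) Take $q=0$ and $\mathbf p$ constant in space, with $-\dot{\mathbf p}$ equal to the spatial lattice average of $\operatorname{Re}u$. Then $\|Q\|\le C|\mathbf p|^2$. Since $\tilde E^{-1}\le Cb^2$ on nonzero modes,

$$|G_{S,b}(\xi,u)|\le G_{S,b}(\operatorname{Re}\xi,0)\,\exp\{C\|\operatorname{Re}u\|_2^2+o(1)\},\tag{14}$$

locally uniformly. Also $G_{S,b}(\operatorname{Re}\xi,0)\le e^{|\operatorname{Re}\xi|}$. By Montel's theorem and a diagonal argument, a subsequence converges to a function $G$ that is entire on every finite-dimensional space of sources.

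(ii) We claim that

$$\Delta_\xi G=G.\tag{15}$$

It suffices to take $\xi$ and $u$ imaginary. Then $\Delta_\xi G_{S,b}$ is the average over $s,s'$ of the insertion $\sum_aN^a(s)N^a(s')$ in (12).

Insert $N^ae^{tN^a}$ at time $s$ and $e^{-tN^a}$ at time $s'$, with complex $|t|\le1/\varepsilon$. The imaginary part of $t$ gives unitary insertions. The real part conjugates the generator between $s'$ and $s$ by a rotation of type $X_2$, which changes its Hermitian part by $O(1)$. By (7) the normalized trace is bounded, so its derivative at $t=0$ is $O(\varepsilon)$. Hence $N^a(s')$ may be replaced by $N^a(s)$.

Next add $t(1-\mathbf N^2)/m_3$ to the generator. By (7), the Golden–Thompson inequality and (11), the normalized trace is at most $1+Ce^{|t|}/S$. Cauchy's estimate on $|t|\le\ln S$ shows that the time-averaged insertion of $1-\mathbf N^2$ is $O(1/\ln S)$. This proves (15).

By rotation invariance, $G(\xi,0)=I(|\xi|)$ for real $\xi$, where $I(x)=\sinh x/x$. The proof of (15) also applies on an arbitrarily long torus, if the sources are supported in $\Lambda$ and $\mathbf N$ is replaced by $\mathbf N_\Lambda$.

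(iii) Let $\xi=K\mathbf e_z$, and let $u$ be a trigonometric polynomial with $u^y,u^z$ imaginary. Write $\mathcal C=(-\Delta)^{-1}$ on mean-zero functions of the continuum torus, and choose
$$q=-\mathcal C\operatorname{Im}u^x,\qquad\mathbf p=\mathbf e_x\,\partial_s\mathcal C\operatorname{Re}u^x .$$
Then $\operatorname{Re}u^x+\dot p^x=-\Delta_\perp\mathcal C\operatorname{Re}u^x$, so $\sum_r h_r=0$. The exponent in the cost of removing $h$ tends to
$$\tfrac12\int\big(|\nabla_\perp\mathcal C\operatorname{Re}u^x|^2+\dot q^2\big).$$
Let $Q_0$ be the value of $Q$ at $\mathbf n_r=\mathbf e_z$. Then
$$\int Q_0\,ds\to\int\big(\tfrac12|\nabla_\perp q|^2+\tfrac12|\mathbf p|^2+q\operatorname{Im}u^x\big).$$
These two expressions add up to $\frac12\operatorname{Re}(u^x,\mathcal Cu^x)$, where the bracket is now the bilinear integral over the torus.

To control $Q-Q_0$, use $(n^x)^2+(n^y)^2\le2(1-n^z)+1/S$ and $|n^a|\le\gamma+(n^a)^2/\gamma$. For $0<\gamma<1$ they give
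$$Q\le Q_0+C\gamma+(C/\gamma)(1-N^z)+o(1).$$
The term with $N^z$ merely shifts $K$, and therefore

$$|G(K\mathbf e_z,u)|\le I(K-C/\gamma)\,\exp\Big\{\frac C\gamma+C\gamma+\frac12\operatorname{Re}(u^x,\mathcal Cu^x)\Big\}.\tag{16}$$

Now put $G_K(\xi,u)=G(K\mathbf e_z+\xi,u)/I(K)$ and let $K\to\infty$ along a convergent subsequence. By (14), the limit is bounded by $\exp(\operatorname{Re}\xi^z+C\|u\|_2^2)$. By Liouville's theorem it equals $e^{\xi^z}g(u)$, with $g(0)=1$.

Letting $K\to\infty$ and then $\gamma\to0$ in (16) shows that $g(u)\exp[-\frac12(u^x,\mathcal Cu^x)]$ is bounded in $u^x$. It is therefore independent of $u^x$. Analytic continuation and the symmetry between $x$ and $y$ give

$$g(u)=\exp\big\{\tfrac12(u^x,\mathcal Cu^x)+\tfrac12(u^y,\mathcal Cu^y)\big\}\,g(u^z\mathbf e_z).\tag{17}$$

The bound $|g|\le e^{C\|u\|_2^2}$ and Cauchy's estimate make $g$ continuous in $L^2$. Thus (17) also holds for combinations of cube indicators.

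*Pinning of the Goldstone modes:*

Let $\phi_B$ denote the average of $\mathbf n$ over a unit cube $B$. For a Schwartz function $W=\int\hat W(k)\exp(i\sum_Bk_B\cdot\phi_B)\,dk$, define
$$\langle W\rangle=Z^{-1}\int\hat W(k)\,Z\Big[i\sum_Bk_B1_B\Big]dk .$$
This average is rotation invariant. It need not be positive. We choose

$$W=\prod_B\chi(\phi_B^z)\,e^{-|\mathbf e_z\times\phi_B|^2/2\varepsilon^2}\prod_{\langle BB'\rangle}e^{-\kappa(\phi_B^z-\phi_{B'}^z)^2/2\varepsilon^2},\tag{18}$$

where $\kappa>0$, and $\chi$ is real and smooth, supported in $[1/2,2]$, with $\chi(1)=1$.

Write $\phi_B=\phi+\varepsilon\eta_B$ with $\sum_B\eta_B=0$. The characteristic function of $(\phi,\eta)$ is $G_{S,b}(i\xi,iu)$ with $u=\sum u_B1_B$. By (7) its modulus is at most one. Averaging $W$ over the direction $\omega$ of its axis gives $\langle W\rangle=\varepsilon^2\langle F_\varepsilon\rangle$, where
$$F_\varepsilon=\int\frac{d\omega}{4\pi\varepsilon^2}\,e^{-v|\omega\times\phi|^2/2\varepsilon^2-U_\omega(\eta)}\prod_B\chi(\omega\cdot\phi+\varepsilon\,\omega\cdot\eta_B),$$
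$$U_\omega(\eta)=\frac12\sum_B|\omega\times\eta_B|^2+\frac\kappa2\sum_{\langle BB'\rangle}[\omega\cdot(\eta_B-\eta_{B'})]^2 .$$

The form $U_\omega$ is positive definite, and the integrand is supported in $1/2\le\omega\cdot\phi\le2$. Substitute $\omega=\sqrt{1-\varepsilon^2a^2}\,\hat\phi+\varepsilon a$, with $\hat\phi=\phi/|\phi|$ and $a\perp\phi$. On the support, $a^2\phi^2\ge\max(a^2/4,\phi^2-4)$. The integrand and all its derivatives therefore have Gaussian decay in $(a,\phi,\eta)$, uniformly in $\varepsilon\le1$. Hence, in Schwartz space,
$$F_\varepsilon\to F_0=\frac{\chi(|\phi|)^v}{2v|\phi|^2}\,e^{-U_{\hat\phi}(\eta)} .$$

By dominated convergence, $\langle F_\varepsilon\rangle\to\mathcal P[F_0]$, where $\mathcal P$ is the distribution with characteristic function $G(i\xi,iu)$. Equation (15) says that $(|\phi|^2-1)\mathcal P=0$. Since both $\mathcal P$ and $F_0$ are rotation invariant,
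$$\mathcal P[e^{K\phi^z}F_0]=\mathcal P[I(K|\phi|)F_0]=I(K)\,\mathcal P[F_0].$$
We may thus evaluate $\mathcal P[F_0]$ with $G_K$ in place of $G$, and let $K\to\infty$.

By (17), the components $\eta^x,\eta^y$ give a Gaussian integral. The component $\eta^z$ gives a Gaussian average of $g(i\sqrt\kappa\,u^z\mathbf e_z)$. This tends to one as $\kappa\to0$, uniformly over all limit points, by (14). Consequently

$$\langle W\rangle=\frac{\varepsilon^2}{2v}\prod_{k\ne0}\frac1{1+\sigma(k)}\,[1+o(1)],\qquad\sigma(k)=\sum_{l\in k+2\pi\mathbb Z^3}\frac1{l^2}\prod_{i=1}^3\frac{\sin^2(l_i/2)}{(l_i/2)^2}.\tag{19}$$

The product runs over the Brillouin zone of the cubes, and $S,b\to\infty$ is taken before $\kappa\to0$. As the sequence was arbitrary, no relation between $S$ and $b$ is required.

The function $k^2[1+\sigma(k)]$ is smooth near zero and equals one there. For $\theta$ supported inside the zone, $\ln(1+\sigma)+\theta\ln k^2$ is therefore smooth and periodic, and vanishes at zero. Its Riemann sums converge faster than any power. By (6), $Z_0=2v\varepsilon^{-2}e^{-D(m)}$. For $M\le m_i\le\Gamma M$ with $\Gamma$ fixed, we obtain

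$$\ln(Z_0\langle W\rangle)=\text{const}\cdot v+O(M^{-1})+o(1),\tag{20}$$

where $o(1)$ is the error in (19).

The pinned model keeps its transfer matrices. By (8), a spatial layer of cubes contributes $\mathsf T[\psi]=(\mathsf A[\psi]\mathsf A[\bar\psi]^\dagger)^{b/2}$, and $\mathsf T[\psi]^\dagger=\mathsf T[\bar\psi]$. The same adjoint relation holds for a time layer.

Write the coupling between adjacent layers in (18) as an average of $e^{ip(\phi^z-\phi'^z)}$ over Gaussian variables $p$. A layer with its own real weight $W'$ then has the kernel
$$\int\hat W'(k)\,\mathsf T[ik+i(p'-p)\mathbf e_z]\,dk.$$
Taking the adjoint exchanges $p$ and $p'$. The kernel thus defines a self-adjoint Hilbert–Schmidt operator with respect to the Gaussian measure, independent of the number of layers. Hence, for an even number $n$ of layers in any direction, $Z\langle W\rangle$ is a limit of sums $\sum_j\lambda_j^n$ with $\lambda_1\ge\lambda_2\ge\dots\ge0$.

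*Corrections on a finite torus:*

We first let $S\to\infty$ at fixed $L_1,L_2,L_3$. Put $\nu_r=S(1-n_r^z)$ and $H_\mu=H+\mu S\sum_r(\nu_r+\frac12)$, with $0<\mu\le1$.

In the Holstein–Primakoff representation, $H/S$ is a sum of squares of operators that converge on finite-particle vectors. These vectors give the harmonic upper bounds on the eigenvalues of $H_\mu/S$. The term $\mu\sum\nu_r$ makes sequences of bounded energy precompact, so lower semicontinuity gives the matching lower bounds. The same term dominates the trace. Thus
$$\operatorname{Tr}e^{-\beta H_\mu}\to\prod_k\frac1{2\sinh[\beta\omega_k(\mu)/2]},\qquad\omega_k(\mu)=S\sqrt{[E(k)+\mu][E(k+(\pi,\pi))+\mu]} .$$

To remove the field, consider the radial function $J(\xi)=Z^{-1}\operatorname{Tr}e^{-\beta H+\xi\cdot\mathbf N}$. By (10) and (11),
$$\Delta J/J=\sum_a(N^a;N^a)=1+O(1/S)$$
for $|\xi|\le x=\beta\mu S^2L_1L_2$. Comparison for the radial equation gives $J=I(x)\exp O((1+x)/S)$ at $|\xi|=x$. Since $x/S=O(\mu)$ and $x\to\infty$,
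$$Z=2x\operatorname{Tr}e^{-\beta H_\mu}\,e^{O(\mu)+o(1)}.$$
As $\mu\to0$, the two soft modes contribute $(8\mu\beta^2S^2)^{-1}$, so

$$\lim_{S\to\infty}\frac{4\beta Z}{L_1L_2}=\prod_{k\ne0,(\pi,\pi)}\frac1{2\sinh[\beta\omega_k(0)/2]}.\tag{21}$$

The factor $L_1L_2/4\beta$ is the rotor factor in (5). Near each of its two zeros, $\omega_k(0)/c=|k|+O(|k|^3)$, with $k$ measured from that zero, and the remainder has four integrable derivatives. For large tori of bounded shape, Poisson summation therefore turns the zero-point sum into $\text{const}\cdot V+V\Phi(L_1,L_2)+o(1)$. The thermal sum converges to the one in (5). Writing $\mathcal R=\ln(Z/Z_0)$, we have

$$\lim_{S\to\infty}\mathcal R=\text{const}\cdot V+o(1)\qquad(\min L_i\to\infty).\tag{22}$$

It remains to pass to all larger sizes at fixed $S$. Put $y(m)=\ln(Z\langle W\rangle)$, regard it as a function of one side $n=m_i$, and let $d=2y(M)-y(2M)$ with $M$ even. The largest of the weights $\lambda_j^M/\sum_l\lambda_l^M$ is at least the sum of their squares, which is $e^{-d}$. Hence $\sum_{j>1}(\lambda_j/\lambda_1)^M\le e^d-1$, and

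$$0\le y(n)-n\ln\lambda_1\le(e^d-1)^{n/M}\qquad\text{for even }n\ge M.\tag{23}$$

In the Trotter limit, $\ln\lambda_1$ is taken along a convergent subsequence. This is the purity estimate of Refs. [12–14].

Call a function of $m$ *$\delta$-linear* on a set if it differs there from a multiple of $v$ by at most $\delta$. Suppose that $y$ is $\delta$-linear on $\{M,2M\}^3$, with $\delta$ small depending on $\Gamma\ge8$. Two facts follow.

(i) The function $y$ is $C_\Gamma\delta$-linear, with the same multiple, on all even $m\in[M,\Gamma M]^3$. Indeed, $d\le3\delta$ on each edge of the original set. Equation (23) at $n=M$ fixes $\ln\lambda_1$ up to $O(\delta/M)$, and then controls all $n\le\Gamma M$. Apply this in the three directions in turn.

(ii) The function $y$ is $C\delta^2$-linear on $\{2M,4M\}^3$, with an absolute constant $C$. Indeed, by (i), $d=O(\delta)$ on every coordinate line through this set. By (23), changing one side from $2M$ to $4M$ changes $y/v$ by $O(\delta^2/M^3)$.

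We now choose the constants. Fix $\Gamma$ and a small $\delta$. By (20), choose an even $M\ge1/\delta$, then $\kappa$, and then $S_0$ and an even $b_0$, so that $y(m)-\mathcal R(bm)$ is $\delta/2$-linear on the even points of $[M,\Gamma M]^3$ for all $S\ge S_0$ and even $b\ge b_0$. By (22), after enlarging first $b_0$ and then $S_0$, the statement

$$\mathcal R(bm)\ \text{is }\delta\text{-linear on }\{M,2M\}^3\tag{24}$$

holds at $b=b_0$ for every $S\ge S_0$.

Suppose (24) holds at some $b\ge b_0$. Then $y$ is $2\delta$-linear on $\{M,2M\}^3$. By (ii), $\mathcal R(bm)$ is $(4C\delta^2+\delta/2)$-linear on $\{2M,4M\}^3$. For $\delta\le1/(8C)$ this is (24) at $2b$. Hence (24) holds for all $b=2^jb_0$.

Write the linear function in (24) as $a_bV$. Comparison at $L_i=2bM$ gives $|a_b-a_{2b}|\le2\delta/(2bM)^3$. Therefore $a_b$ lies within $\delta/(bM)^3$ of its limit, which is $\lim V^{-1}\ln Z=-e_\infty/c$. By (i),
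$$|\mathcal R(bm)+e_\infty V/c|\le C_\Gamma\delta$$
for all even $m\in[M,\Gamma M]^3$ and all $b=2^jb_0$.

Any sufficiently large torus with side ratios at most $\Gamma/8$ lies in one of the boxes $b[2M,\Gamma M/2]^3$. There the last estimate holds on a grid of mesh $2b$, and the second derivatives of $\ln Z_0$ are $O((bM)^{-2})$. A convex function lies below each chord and above the extensions of the neighboring chords. Applying this to $\ln Z$ in each direction bounds the error between grid points by $C_\Gamma(\delta+M^{-2})$. Since $\delta$ and $\Gamma$ were arbitrary, (4) is proved.

*Passage to the strip:*

Monotonicity in $L_2$ is not enough here, because the rotor factor in $Z_0$ grows without bound with the size. We need to show that the leading spatial transfer eigenvalue comes with a full Anderson tower [16]. Precisely, we claim that

$$\ln\frac{Z(L_1,2L_2,L_3)}{Z(L_1,L_2,L_3)}\le-\frac{V}{c}f(L_1,T)\le\ln Z(L_1,L_2,L_3)-\ln\frac{\rho_sL_1L_3}{cL_2}+C_0.\tag{25}$$

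Here $L_2$ is a multiple of four, the side ratios are bounded, and $S$ and the sizes are sufficiently large. The constant $C_0$ does not depend on the bound on the ratios. The left inequality is convexity.

For the right one, put $\ell=L_2/2$. Consider a torus made of $n$ slabs of size $L_1\times\ell\times L_3$, with partition function $Z_n$ and slab averages $\phi_i$. For $j=2,4$ adjacent slabs and $n\ge j$, define
$$P_j(n)=\Big\langle\prod_{i=1}^j\chi(\phi_i^z)\,e^{-|\mathbf e_z\times\phi_i|^2/2\varepsilon_*^2}\Big\rangle,\qquad\varepsilon_*^2=\Omega^2\frac{c\,\ell}{\rho_sL_1L_3},$$
with a constant $\Omega\ge1$.

Write $\phi_i=\phi+\varepsilon_*\eta_i$ with $\sum\eta_i=0$. The sources for $\eta$ are static, have zero sum, and depend only on $r_2$. Since $\tilde E(0,k_2)=2(1-\cos k_2)$, the form $(h,\tilde E^{-1}h)$ is at most $L_1$ times the sum of the squared partial sums of $h$ along $r_2$. Equations (7) and (9) therefore bound the generating function of $(\phi,\eta)$ by
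$$\exp\{|\operatorname{Re}\xi|+C|\operatorname{Re}u|^2/\Omega^2\},$$
with an absolute $C$, for every $n$.

Let $S$ and the sizes tend to infinity, with $n$ arbitrary. Every limit point of the generating function is rotation invariant and obeys this bound. It also obeys (15), where $\Lambda$ is the union of the $j$ slabs. As $\Omega\to\infty$, Montel's and Liouville's theorems force all these limit points to converge to $I(|\xi|)$, independently of $u$ and uniformly in the shape.

The rotation average of the weight is $\varepsilon_*^2F_{\varepsilon_*}$, with $\kappa=0$ and $v=j$. It no longer decays in $\eta$, but its derivatives grow at most polynomially. After division by a product of hyperbolic cosines of the coordinates of $\eta$, it again converges in Schwartz space. These cosines only shift $u$ by bounded real amounts, so dominated convergence still applies.

It follows that $P_j/\varepsilon_*^2\to1/(2j)$ in the two successive limits. Fix an absolute $\Omega$ such that, eventually, $P_j(n)$ lies within a factor two of $\varepsilon_*^2/(2j)$ for every $n$.

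Let $\mathsf T\ge0$ be the transfer matrix of a slab and $\Pi=\Pi^\dagger$ that of a pinned slab. Then
$$\operatorname{Tr}(\mathsf T^n\Pi^4)\le\|\Pi\|^2\operatorname{Tr}(\mathsf T^n\Pi^2)\le\operatorname{Tr}(\Pi^2)\operatorname{Tr}(\mathsf T^n\Pi^2).$$
In the Trotter limit this reads
$$Z_{n+4}P_4(n+4)\le Z_2P_2(2)\,Z_{n+2}P_2(n+2).$$
Hence $Z_{n+4}/Z_{n+2}\le4\varepsilon_*^2Z_2$. Letting $n\to\infty$ proves (25).

Insert (4) into (25), using (5) with $L_2$ and $L_3$ interchanged. For $L_2\ge\max(L_1,L_3)$, the last sum in (5) is bounded by an absolute constant. The function $p(L_1,L_3)=(e_\infty-f)/c$ therefore satisfies
$$|p-\Phi(L_1,L_3)|\le C_1/V$$
with an absolute $C_1$. Since $\Phi\ge\zeta(3)/[\pi\min(L_1,L_3)^3]$, choosing $L_2/\min(L_1,L_3)$ large proves (2) whenever $L_1/L_3$ stays in a compact subset of $(0,\infty)$.

For $\Gamma L_1\le L_3\le\infty$, convexity of $L_3p$ and monotonicity of $p$ give
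$$2p(L_1,2\Gamma L_1)-p(L_1,\Gamma L_1)\le p(L_1,\infty)\le p(L_1,L_3)\le p(L_1,\Gamma L_1).$$
Throughout this range, $\Phi=\zeta(3)[1+O(\Gamma^{-2})]/(\pi L_1^3)$. Thus (2) follows by taking $\Gamma$ large. The same argument with $L_1$ and $L_3$ interchanged, and widths rounded to even integers, covers $L_1\ge\Gamma L_3$. This completes the proof of (2).

*Size corrections in the ground state:*

Below, $o(1)$ is understood in the uniform sense of (2). At $T=0$ the energy per spin of the strip is

$$e(L)=e_\infty-\frac{\zeta(3)\,c}{\pi L^3}\,[1+o(1)].\tag{26}$$

At each fixed large $S$, the quantity $L^3[e_\infty-e(L)]$ therefore stays between two positive constants as $L\to\infty$. Their ratio can be made arbitrarily close to one by increasing $S$. This confirms the ordered-phase amplitude found in Ref. [1].

*Size corrections at low temperatures:*

The function $\beta f$ is concave in $\beta$, and $L_3|\partial_{L_3}^2(L_3\Phi)|\le C\Phi$. Difference quotients with relative step $\sqrt\delta$ therefore allow us to differentiate (2). The internal energy per spin, taken as either one-sided derivative, is

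$$e(L,T)=e_\infty+\frac{c}{2\pi}\sum_{(m,n)\ne(0,0)}\frac{2n^2c^2/T^2-m^2L^2}{(m^2L^2+n^2c^2/T^2)^{5/2}}+o(c\,\Phi).\tag{27}$$

This holds for every value of $LT/c$.

(i) For $T\gg c/L$, including the infinite plane,

$$f-e_\infty=-\frac{\zeta(3)T^3}{\pi c^2}[1+o(1)],\qquad e-e_\infty=\frac{2\zeta(3)T^3}{\pi c^2}[1+o(1)].\tag{28}$$

The entropy per spin is $3\zeta(3)T^2[1+o(1)]/(\pi c^2)$.

(ii) For $T\ll c/L$, Eq. (27) reduces to (26). The finite-temperature formula given for this regime in Ref. [1] has the leading term $+2\zeta(3)c/(\pi L^3)$, which differs from the ground-state formula of that paper. Equation (27) shows that the ground-state value is the correct one.

In conclusion, we have derived the leading size and temperature corrections of the large-spin $J_1-J_2$ antiferromagnet from its Hamiltonian, with a small relative error that is uniform as $L\to\infty$ and $T\to0$. The threshold $S_0$ comes from compactness arguments and is not explicit. At fixed $S$ the exponents are exact, while the amplitudes are determined within a factor $1\pm\delta$, which leaves room for the renormalization of $c$. The quantum critical point and the exponentially small gap of the strip, also discussed in Ref. [1], are not covered by this proof.
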